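\documentclass{amsart}

\title{Hilbert's Tenth Problem for function fields over non-closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Main}{Theorem}
\newtheorem*{Def}{Definition}
\newtheorem*{Ex}{Example}
\newtheorem*{Rem}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\chr}{char}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{abstract}
We study for which fields $K$ Hilbert's Tenth Problem is undecidable over
the function fields of curves over $K$. For algebraically closed $K$ this is
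an old question, which we leave open. We show that in positive characteristic
it is the only remaining case: undecidability holds over every other constant
field. In characteristic $0$, we obtain undecidability whenever $K$ is neither
algebraically nor real closed and contains a large subfield, in particular
when it contains $\overline{\Q}$ or carries a non-trivial henselian valuation.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a function field in one variable over a field $K$. Hilbert's Tenth
Problem over $F$ asks for an algorithm which decides whether a system of
polynomial equations, with coefficients in a given finitely generated subring
of $F$, has a solution in $F$. One expects that for a suitable subring there
is no such algorithm, whatever $K$ is (see \cite{PZ00} for a survey).

The classical examples in which this has been confirmed are
$$\mathbb{R}(t),\qquad \mathbb{F}_q(t),\qquad \Q_p(t)\ (p\neq2)
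\qquad\text{and}\qquad \C(s)(t),$$
due to Denef (\cite{Den78}), Pheidas and Videla (\cite{Phe91}, \cite{Vid94}),
and Kim and Roush (\cite{KR95}, \cite{KR92}). Each proof draws on a special
feature of the constant field, and so do the later generalizations.
Moret-Bailly and Eisentr\"ager treat formally real function fields and
function fields over subfields of $p$-adic fields, $p$ odd (\cite{MB05},
\cite{Eis07}). Eisentr\"ager treats constant fields which are finitely
generated and transcendental over an algebraically closed field
(\cite{Eis04}, \cite{Eis12}). Demeyer treats certain valued fields of residue
characteristic $0$ whose value group is not $2$-divisible (\cite{Dem09}).
The two most general results known to us are the following.
Eisentr\"ager and Shlapentokh prove undecidability for all function fields of
characteristic $p>0$ which do not contain $\Fpbar$ (\cite{ES17}). Becher,
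Daans and Dittmann prove it when $K$ is a global field, or a large field with
a separable extension of degree divisible by $4$ (\cite{BDD}).

These results leave out most constant fields $K$ which contain an
algebraically closed field $k$. There is a reason for this. The field $k(t)$
is existentially closed in $K(t)$, so equations with coefficients in $k(t)$
only lead back to the open problem for $k(t)$. One has to use the way in which
$K$ fails to be algebraically closed, and $K$ need not have an ordering, a
useful valuation or an extension of even degree. We show that the failure
itself is enough.

\begin{Main}
Let $K$ be a field which is neither algebraically nor real closed. Assume that
$K$ has positive characteristic or contains a large subfield. Then Hilbert's
Tenth Problem is undecidable over every function field in one variable over
$K$.
\end{Main}

In positive characteristic, this settles the problem for all constant fields
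which are not algebraically closed. The new case is $\Fpbar\subseteq K$; for
the other one we quote \cite{ES17}. In characteristic $0$, it settles the
problem for all large fields, and for all extensions of $\overline{\Q}$,
other than the algebraically or real closed ones. We prove nothing about
$\C(t)$ or $\Fpbar(t)$. Nor does the theorem cover constant fields of
characteristic $0$ without a large subfield, and we cannot decide whether it
applies to $\Q^{\mathrm{ab}}$.

Our first step follows the work of Jahnke and Koenigsmann on definable
henselian valuations (\cite{JK15}). They pass to a finite extension which has
a cyclic extension of prime degree, as one such extension already makes a
valuation visible to first-order formulae. They then quantify over a uniformly
interpretable family of finite extensions to bring the information back down.
Our second step resembles theirs, with existential formulae. A cyclic extension of the
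constants gives a formula which tests whether a point of an abelian variety
$A$ vanishes at one fixed place. The formula has to be correct only in one
direction, over the henselian field $K((\tau))$, and has to accept only a
small supply of points. We then quantify over a family of finite extensions
of $F$ indexed by $R\in A(K)$, and take traces. This defines, up to a bounded
denominator, the set of multiples of $R$ uniformly in $R$.

Several other ideas are borrowed. Elliptic curves as a source of the integers
go back to \cite{Den78}. The use of Tsen's Theorem, and of divisibility in a
lattice of rank $2$ to encode multiplication, are from \cite{KR92} and
\cite{Eis04}. Forcing a variable to be constant by placing it on a variety
without non-constant points is a standard device (see \cite{Koe02}). For large
fields, we follow \cite{BDD} in combining a local-global principle over
$k((\eps))$ with existential closedness. The trace construction and the test
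for twisted points in section 3.2 seem to be new. They need no information on
Mordell--Weil ranks over $F$, and they work for every prime.

Section 2 collects what we need on diophantine sets, large fields and elliptic
curves. Section 3 contains the proofs. We first show that a test as above
implies undecidability. We then construct tests, first for constant fields
containing an algebraically closed field and then for those containing a large
field, and finish with the theorem and some examples.

\section{Diophantine sets, large fields and elliptic curves}
\subsection{Diophantine sets}
By a \emph{function field over $K$} we mean a finitely generated extension of
transcendence degree $1$. \emph{Curves} are smooth, projective and
geometrically integral.

A subset of $F^n$ is \emph{diophantine} if it is defined by an existential
formula in the language of rings with parameters from $F$. For a variety $V$
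over $F$, a subset of $V(F)$ is diophantine if it is so on each chart of a
finite affine cover. Equivalently, it is the image of $Z(F)$ under a morphism
$Z\to V$, where $Z$ is an $F$-scheme of finite type, which may be taken to be
affine. We use formulae and schemes interchangeably in this way.

We say that Hilbert's Tenth Problem is \emph{undecidable over $F$} if it is so
for coefficients in some finitely generated subring of $F$. This means that
the existential theory of $F$ with finitely many suitable parameters is
undecidable.

\begin{Lem}\label{finite}
Let $F'/F$ be finite. If Hilbert's Tenth Problem is undecidable over $F'$,
then it is undecidable over $F$.
\end{Lem}
\begin{proof}
Expand in a basis of $F'$ over $F$. The structure constants and the
coordinates of the parameters are finitely many elements of $F$.
\end{proof}

\begin{Thm}[\cite{Mat70}, \cite{DL78}, \cite{Den80}]\label{orders}
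Hilbert's Tenth Problem is undecidable over every order $\Lambda$ in an
abelian number field.
\end{Thm}
\begin{proof}
The field is totally real or a quadratic extension of a totally real field.
For its ring of integers $\Lambda'$, the statement is in the papers cited.
Choose $f\geq1$ with $f\Lambda'\subseteq\Lambda$. Then $f\Lambda'$ is a finite
union of cosets of $f\Lambda$, so is diophantine in $\Lambda$. The map
$a\mapsto fa$ therefore interprets $\Lambda'$ existentially in $\Lambda$.
\end{proof}

Lemma \ref{finite} allows us to enlarge the constant field, and so to put the
function field in a convenient form.

\begin{Def}
Let $C$ be a curve over $K$. A non-constant function $t\in K(C)$ is
\emph{split} if its polar divisor is a sum of distinct $K$-rational points.
\end{Def}

If $t$ is split of degree $d$, then $K(C)/K(t)$ is separable and
\begin{equation}\label{split}
K(C)\otimes_{K(t)}K((1/t))\cong K((1/t))^d.
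\end{equation}
A split function remains split over every extension of $K$.

\begin{Lem}\label{prepare}
Let $F$ be a function field over $K$. Then there is a finite extension $K'/K$
such that a compositum $FK'$ is the function field of a curve over $K'$ with
a split function.
\end{Lem}
\begin{proof}
The field $F\overline{K}$ is the function field of a curve over
$\overline{K}$. Take a separating function, and compose it with a M\"obius
transformation so that $\infty$ is not a branch point. All these data are
defined over a finite extension of $K$.
\end{proof}

\subsection{Large fields and cyclic algebras}
A field $k$ is \emph{large} if every smooth curve over $k$ with a rational
point has infinitely many. Separably closed, real closed, PAC and
non-trivially henselian valued fields are large, and so are algebraic
extensions of large fields (see \cite{Pop14}).

\begin{Thm}[\cite{Pop96}, Proposition 1.1]\label{ec}
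A large field $k$ is existentially closed in $k((\eps))$.
\end{Thm}

\begin{Thm}[\cite{CPS12}, Theorem 4.3]\label{lgp}
Let $M$ be a function field over a complete discretely valued field. Then the
map $\Br(M)\to\prod_w\Br(M_w)$ is injective, where $M_w$ runs through the
completions of $M$ at all its discrete valuations.
\end{Thm}

We write $\wp(W)=W^p-W$ in characteristic $p$. Recall that the cyclic algebra
$(a,b)$ of prime degree $\ell$ over a field $M$ containing a primitive
$\ell$th root of unity splits iff $b$ is a norm from $M[W]/(W^\ell-a)$.
Likewise, in characteristic $p$, the algebra $[a,b)$ splits iff $b$ is a norm
from $M[W]/(\wp(W)-a)$. We also use Tsen's Theorem in the following form: if
$M_0$ is a function field over an algebraically closed field and $M_1/M_0$ is
cyclic, then the norm $M_1\to M_0$ is surjective. See \cite{GS06}, Chapters 2,
4 and 6.

\subsection{Elliptic curves}
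Elliptic curves are given in Weierstrass form, with coordinates $x$ and $y$,
and $\End(E)$ denotes the ring of geometric endomorphisms. Let $C$ be a curve
over $K$. We say that $E$ \emph{avoids} $C$ if $E$ is not an isogeny factor of
the Jacobian of $C$ over $\overline{K}$. In this case there is no non-constant
morphism $C\to E$ over $\overline{K}$. Hence
\begin{equation}\label{const}
A(K(C))=A(K)
\end{equation}
for every abelian variety $A$ over $K$ which is geometrically a power of $E$.

\begin{Lem}\label{avoid}
Let $C$ be a curve over $K$ and $\ell$ a prime. In each of the following
cases there is an elliptic curve $E$ as described which avoids $C$.
\begin{enumerate}
\item $\chr K=0$, and $E$ is defined over $\Q$ with $\End(E)=\Z$.
\item $\Fpbar\subseteq K$, and $E$ is defined over $\Fpbar$ with $\End(E)$ an
order in an imaginary quadratic field not contained in $\Q(\zeta_\ell)$.
\item $\Fpbar\subsetneq K$, and $E$ is defined over $K$ with $\End(E)=\Z$.
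\end{enumerate}
\end{Lem}
\begin{proof}
The Jacobian has finitely many simple factors up to isogeny, so it suffices to
find infinitely many geometric isogeny classes in each case. For (1), take
$j$-invariants $1/q$ with $q$ prime. For (3), take $j$-invariants $1/(c-a)$
with $c\in K\setminus\Fpbar$ fixed and $a\in\Fpbar$. These curves have no
complex multiplication, and are distinguished by their places of potentially
multiplicative reduction. For (2), every imaginary quadratic field in which
$p$ splits is the endomorphism algebra of an elliptic curve over $\Fpbar$
(\cite{Deu41}).
\end{proof}

\begin{Thm}[\cite{FP10}, \cite{FJ74}]\label{rank}
Let $E$ be an elliptic curve over $k$. Assume that $k$ is large of
characteristic $0$, or separably closed and not algebraic over a finite field.
Then $E(k)\otimes\Q$ has infinite dimension.
\end{Thm}
In the second case, the statement for $\overline{k}$ is in \cite{FJ74}, and
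it passes to $k$ because $E(\overline{k})/E(k)$ is a torsion group.

\section{Main results}
\subsection{Quantifying over finite extensions}
We begin by isolating what is needed from the constant field. If $Y$ is a
curve over $K$ and $y_0\in Y(K)$, we write $\widehat{K(Y)}$ for the completion
of $K(Y)$ at $y_0$. A point $Q\in A(\widehat{K(Y)})$ of an abelian variety
over $K$ has a specialization $Q(y_0)\in A(K)$. We identify $A(K(Y))$ with the
group of morphisms $Y\to A$.

\begin{Def}
A \emph{zero test} over $K$ consists of
\begin{itemize}
\item a curve $Y$ over $K$ and a point $y_0\in Y(K)$,
\item an abelian variety $A$ over $K$ such that $\Lambda=\End_K(A)$ is an
order in an abelian number field,
\item a non-constant morphism $P\colon Y\to A$ with $P(y_0)=0$, and
\item an existential formula $\Theta(Q,e)$ with parameters in $K(Y)$, whose
free variables range over $A\times A$,
\end{itemize}
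subject to two conditions:
\begin{enumerate}
\item[(Z1)] For every $\rho\in\Lambda$ there is some $e\in A(K)$ such that
$\Theta(\rho P,e)$ holds in $K(Y)$.
\item[(Z2)] If $e\in A(K)$, $Q\in A(\widehat{K(Y)})$ and $\Theta(Q,e)$ holds in
$\widehat{K(Y)}$, then $Q(y_0)=0$.
\end{enumerate}
\end{Def}

A zero test does not refer to the function field $F$. The link with $F$ is
made by identifying a split function on $C$ with a varying function on $Y$.

\begin{Prop}\label{multiples}
Let $K$ be infinite, and let $F=K(C)$ for a curve $C$ with a split function
$t$. Assume that there is a zero test over $K$ with $A(F)=A(K)$. Then there
are an integer $m\geq1$ and a set $W\subseteq A(K)^2$, diophantine over $F$,
such that for all $R,R'\in A(K)$
$$R'\in\Lambda R\ \Longrightarrow\ (R,R')\in W\ \Longrightarrow\
mR'\in\Lambda R.$$
\end{Prop}
\begin{proof}
Let $J$ be the Jacobian of $Y$ and $n=2\dim J+1$. Every morphism
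$Q\colon Y\to A$ with $Q(y_0)=0$ induces a homomorphism $Q_*\colon J\to A$.
As $\Lambda$ is a domain, $A$ is simple over $K$, so $P_*$ is surjective. By
Poincar\'e reducibility there are a $K$-homomorphism $s\colon A\to J$ and an
integer $N\geq1$ with $P_*\circ s=N$.

\emph{Step 1: a family of functions.} We claim that $A$ is a finite disjoint
union of locally closed subvarieties $V$, each equipped with a finite locally
free $V$-morphism
$$\varphi\colon Y\times V\longrightarrow\mathbb{P}^1\times V$$
of degree $n$ with the following property: for every point $R$ of $V$, the
function $t_R=\varphi(\,\cdot\,,R)$ has a simple pole at $y_0$, and its polar
divisor $D_R$ satisfies $[D_R-ny_0]=s(R)$.

By noetherian induction, it suffices to find $\varphi$ over a dense open part
of any given integral closed subvariety $V$ of $A$. Since $Y$ has a rational
point, there is a line bundle on $Y\times V$ whose fibre over $R$ has class
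$s(R)+ny_0$. Over the generic point of $V$ it is very ample, so it has a
section vanishing to order exactly $1$ at $y_0$. As $K(V)$ is infinite, there
is a second section having no zero in common with the first. Both sections
extend, with the same properties, over a dense open subset of $V$. Their
quotient is the desired $\varphi$.

For $R\in A(K)$, we now consider
$$F_R=F\otimes_{K(t)}K(Y),\qquad\text{where $K(t)\to K(Y)$ sends $t$ to $t_R$.}$$
Both $t$ and $t_R$ are separating, so $F_R$ is \'etale over $F$ and over
$K(Y)$. Its degree over $K(Y)$ is $d=[F:K(t)]$.

If $Q\colon Y\to A$ satisfies $Q(y_0)=0$, then
\begin{equation}\label{trace}
\Tr_{K(Y)/K(t)}Q=Q_*(s(R)).
\end{equation}
Indeed, the left hand side is the sum of the values of $Q$ over the zero
divisor of the function $t_R-t$ on $Y\times_KK(t)$, and this divisor is
linearly equivalent to $D_R$.

\emph{Step 2: the diophantine set.} Let $Z$ be an affine $K(Y)$-scheme of
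finite type with a morphism $Z\to A\times A$ representing $\Theta$. Let $W_0$
be the set of $(R,R')\in A(K)^2$ for which there are $Q\in A(F_R)$ and
$e\in A(K)$ such that
$$(Q,e)\text{ lifts to }Z(F_R)\qquad\text{and}\qquad\Tr_{F_R/F}Q=R'.$$
We claim that $W_0$ is diophantine over $F$.

Extend $Z$ and its morphism to $A\times A$ to an affine scheme of finite type
over a dense open subset $Y^\circ$ of $Y$. Fix one of the subvarieties $V$
from Step 1. Let $U\subseteq\mathbb{P}^1\times V$ be the largest open set such
that $\varphi^{-1}(U)$ lies in $Y^\circ\times V$ and is \'etale over $U$. The
complement of $U$ is finite in each fibre over $V$. Hence $(t,R)\in U(F)$ for
every $R\in V(K)$, and the fibre of $\varphi$ over this point is the spectrum
of $F_R$.

Pull $Z$ back to $\varphi^{-1}(U)$, and let $\mathcal{Z}$ be its Weil
restriction to $U$. This is a scheme of finite type, and its $F$-points above
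$(t,R)$ form the set $Z(F_R)$. The trace of the first coordinate $Q$ is a
morphism $\mathcal{Z}\to A$. That the second coordinate equals a given point
$e$ of $A$ is a closed condition on $\mathcal{Z}\times A$. Finally, since
$A(F)=A(K)$, we may let $R$, $R'$ and $e$ range over $A(F)$. So the part of
$W_0$ with $R\in V$ is diophantine, and the claim follows.

\emph{Step 3: $W_0$ contains $(R,N\rho R)$ for all $R\in A(K)$ and
$\rho\in\Lambda$.} Take $Q=\rho P$, and $e$ as in (Z1). Then $(Q,e)$ lifts to
$Z(K(Y))$, hence to $Z(F_R)$. By \eqref{trace},
$$\Tr_{F_R/F}Q=\Tr_{K(Y)/K(t)}Q=\rho P_*(s(R))=N\rho R.$$

\emph{Step 4: if $(R,R')\in W_0$, then $dR'\in\Lambda R$.} Let $Q$ and $e$ be
witnesses, and put $Q'=\Tr_{F_R/K(Y)}Q\in A(K(Y))$. As $t_R$ has a simple pole
at $y_0$, we have $\widehat{K(Y)}=K((1/t_R))$. So \eqref{split} gives
$$F_R\otimes_{K(Y)}\widehat{K(Y)}\cong\widehat{K(Y)}{}^{\,d}.$$
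Let $Q_1,\dots,Q_d$ be the images of $Q$ in the $d$ factors. Each
$\Theta(Q_i,e)$ holds in $\widehat{K(Y)}$, so $Q_i(y_0)=0$ by (Z2). Since
$Q'=Q_1+\dots+Q_d$, we get $Q'(y_0)=0$. Now we compute the trace of $Q$ from
$F_R$ to $K(t)$ in two ways, using \eqref{trace}:
$$dR'=\Tr_{F/K(t)}R'=\Tr_{K(Y)/K(t)}Q'=(Q'_*\circ s)(R).$$
As $Q'_*\circ s\in\Lambda$, this proves Step 4.

The set $W=\{(R,R')\mid(R,NR')\in W_0\}$ and the integer $m=dN$ are as
required.
\end{proof}

\begin{Thm}\label{criterion}
In the situation of Proposition \ref{multiples}, assume further that $A(K)$
contains two points $P_1,P_2$ which are linearly independent over $\Lambda$.
Then Hilbert's Tenth Problem is undecidable over $F$.
\end{Thm}
\begin{proof}
Let $\Sigma\subseteq\Lambda$ be a finite set of representatives for
$\Lambda/m\Lambda$. Then
$$\Lambda P_i=\{mR'+\rho P_i\mid (P_i,R')\in W,\ \rho\in\Sigma\},$$
so $\Lambda P_1$ and $\Lambda P_2$ are diophantine. For $a,b,r\in\Lambda$ we
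have
\begin{equation}\label{mult}
(aP_1+P_2,\;bP_1+rP_2)\in W\iff b=ra.
\end{equation}
Indeed, if $b=ra$, then the second point is $r$ times the first. Conversely,
if the pair lies in $W$, then $mb=\rho a$ and $mr=\rho$ for some
$\rho\in\Lambda$, so $b=ra$.

Taking $a=1$ in \eqref{mult} shows that $\{(rP_1,rP_2)\mid r\in\Lambda\}$ is
diophantine. By \eqref{mult} again, so is
$\{(aP_1,rP_1,raP_1)\mid a,r\in\Lambda\}$. Thus $a\mapsto aP_1$ interprets the
ring $\Lambda$ existentially in $F$, with finitely many parameters, and
Theorem \ref{orders} applies.
\end{proof}

\subsection{Constant fields containing an algebraically closed field}
In this section, $k$ is an algebraically closed subfield of $K$, and $L/K$ is
cyclic of prime degree $\ell$, with Galois group generated by $\sigma$. By
Kummer or Artin--Schreier theory, $L=K(\gamma)$ with
$$\sigma\gamma=\zeta_\ell\gamma\quad\text{if }\ell\neq\chr K,\qquad\qquad
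\sigma\gamma=\gamma+1\quad\text{if }\ell=\chr K.$$
Note that $\gamma$ is transcendental over $k$. We fix an elliptic curve $E$
over $k$ as in case (1) or (2) of Lemma \ref{avoid}, and put
$$A=\ker\big(\Tr\colon\Res_{L/K}E_L\to E_K\big).$$
So for a field $\Omega\supseteq K$, the group $A(\Omega)$ consists of all
$B\in E(\Omega\otimes_KL)$ with $\sum_i\sigma^iB=0$.

Over $L$ we have $A\cong I\otimes E\cong E^{\ell-1}$, where
$I\cong\Z[\zeta_\ell]$ is the augmentation ideal of $\Z[\langle\sigma\rangle]$,
and the Galois action is twisted by the action of $\sigma$ on $I$. Hence
$\Lambda=\End_K(A)$ is the commutant of $\sigma$ in
$\End_\Z(I)\otimes\End(E)$, that is,
$$\Lambda=\End(E)[\sigma]/(1+\sigma+\dots+\sigma^{\ell-1})
\cong\End(E)\otimes\Z[\zeta_\ell].$$
By the choice of $E$, this is an order in an abelian number field.

The idea of the next proof is that the norms from $L((\tau))$ have value
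divisible by $\ell$, whereas by Tsen's Theorem they include a whole function
field over $k$.

\begin{Prop}\label{tsen}
There is a zero test over $K$ with abelian variety $A$.
\end{Prop}
\begin{proof}
Let $v$ be the $\tau$-adic valuation on $L((\tau))$, and let $\sigma$ act on
the coefficients. Put
$$z=\gamma\tau\quad\text{if }\ell\neq\chr K,\qquad\qquad
z=\frac{\tau}{1+\gamma\tau}\quad\text{if }\ell=\chr K.$$
Then $v(z)=1$, and $\sigma z$ equals $\zeta_\ell z$ or $z/(1+z)$ respectively.
So the subfields $k(z)$ and $k((z))$ of $L((\tau))$ are stable under $\sigma$,
and $\sigma z\neq z$.

Choose a uniformizer $\vartheta\in k(E)$ at the origin. Expansion in
$\vartheta$ gives an embedding $k(E)\to k((z))$ with $\vartheta\mapsto z$,
that is, a point $\pi\in E(k((z)))$. This point specializes to $0$, and its
coordinates are algebraic over $k(z)$. Consider the fields
$$M_1=k(z,\pi,\sigma\pi,\dots,\sigma^{\ell-1}\pi),\qquad M_0=M_1^{\sigma},
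\qquad\Phi=(LM_1)^{\sigma}.$$
Then $M_0$ and $M_1$ are function fields over $k$, the extension $M_1/M_0$ is
cyclic of degree $\ell$, and $M_1=M_0(z)$.

As $z$ is transcendental over $L$ and $k$ is algebraically closed, $L$ and
$M_1$ are linearly disjoint over $k$. Therefore $\Phi\otimes_KL=LM_1$ is the
function field of a curve over $L$. Since $L/K$ is separable, $\Phi=K(Y)$ for
a curve $Y$ over $K$. We have
$$K(\tau)\subseteq\Phi\subseteq K((\tau)),$$
so $v$ determines a point $y_0\in Y(K)$ with $\widehat{K(Y)}=K((\tau))$. Put
$$P=\sigma\pi-\pi\in A(K(Y)).$$
Then $P(y_0)=0$. Also $P\neq0$, because
$\vartheta(\sigma\pi)=\sigma z\neq z=\vartheta(\pi)$. Hence $P$ is
non-constant.

For a field $\Omega\supseteq K(Y)$, let
$$\mathcal{D}(\Omega)=\Big\{\sum_{i=0}^{\ell-1}f_iz^i\ \Big|\
f_0,\dots,f_{\ell-1}\in N_{\Omega\otimes L/\Omega}(\Omega\otimes_KL)\Big\}
\subseteq\Omega\otimes_KL,$$
where the $f_i$ are allowed to be $0$. Let $\Theta(Q,e)$ say:
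\begin{quote}
$Q=0$, or $Q=\sigma B-B$ for some affine point $B\in E(\Omega\otimes_KL)$ with
$x(B),y(B)\in\mathcal{D}(\Omega)$.
\end{quote}
Written in a basis of $L/K$, this is an existential formula with parameters in
$K(Y)$. It does not involve $e$.

We check (Z1). By Tsen's Theorem, every element of $M_0$ is a norm from $M_1$,
and hence from $K(Y)\otimes_KL$, as both norms are given by $\prod_i\sigma^i$.
Since $M_1=\bigoplus_{i<\ell}M_0z^i$, we get
$M_1\subseteq\mathcal{D}(K(Y))$. Given $\rho\in\Lambda$, lift it to
$\tilde\rho\in\End(E)[\sigma]$ and put $B=\tilde\rho\pi\in E(M_1)$. Then
$\rho P=\sigma B-B$, so $\Theta(\rho P,0)$ holds in $K(Y)$.

For (Z2), let $f=\sum f_iz^i\in\mathcal{D}(K((\tau)))$. A non-zero norm from
$L((\tau))$ has value divisible by $\ell$. So the non-zero terms $f_iz^i$ have
values congruent to $i$ modulo $\ell$, and in particular distinct values. If
$v(f)\geq0$, it follows that $v(f_0)\geq0$ and that $v(f_iz^i)>0$ for $i>0$.
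The residue of $f$ is then that of $f_0$, and lies in $K$.

Now let $Q=\sigma B-B$ with $x(B),y(B)\in\mathcal{D}(K((\tau)))$. Either $B$
specializes to $0$, or both of its coordinates are integral and have residues
in $K$. In both cases the specialization of $B$ is fixed by $\sigma$, so
$Q(y_0)=0$.
\end{proof}

The group $A(K)$ may well be finite, so we still have to produce the two points
required in Theorem \ref{criterion} without losing the extension $L/K$.

\begin{Lem}\label{points}
There is a finite extension $K'/K$ of degree prime to $\ell$ such that $A(K')$
contains two points which are linearly independent over $\Lambda$.
\end{Lem}
\begin{proof}
Let $h=x$ if $\ell$ is odd, and $h=y$ if $\ell=2$. Then
$h\colon E\to\mathbb{P}^1$ has degree $2$ or $3$, prime to $\ell$, and is
totally ramified over $\infty$. It is separable, since its degree is prime
and $E$ has genus $1$. Let $S\subseteq\mathbb{P}^1(k)$ be its branch locus.

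The field $k(\gamma)$ is rational, and $\sigma$ acts on it with order $\ell$.
For generators $u_1,u_2$ of $k(\gamma)$ over $k$, let $S_{ij}$ be the set of
places of $k(\gamma)/k$ at which $\sigma^iu_j$ takes a value in $S$, where
$0\leq i<\ell$ and $j=1,2$. We choose $u_1,u_2$ such that these $2\ell$ sets
are pairwise disjoint. This is possible because $\mathrm{PGL}_2$ acts doubly
transitively on $\mathbb{P}^1$ and $\sigma^i$ has finitely many fixed points
for $0<i<\ell$, so that each of the finitely many possible coincidences
defines a proper closed subset of $\mathrm{PGL}_2\times\mathrm{PGL}_2$.

Let $K_\ell$ be the fixed field of an $\ell$-Sylow subgroup of the absolute
Galois group of $K$. The fibre $h=u_j$ is \'etale of degree prime to $\ell$,
and $LK_\ell$ has a pro-$\ell$ absolute Galois group. So there is
$B_j\in E(LK_\ell)$ with $h(B_j)=u_j$. Choose a finite subextension $K'/K$ of
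$K_\ell/K$ with $B_1,B_2\in E(LK')$, and extend $\sigma$ to $LK'$ over $K'$.
The field $k(\sigma^iB_j)$ contains $k(\sigma^iu_j)=k(\gamma)$. Over
$k(\gamma)$, it is unramified outside $S_{ij}$ and totally ramified at the
pole of $\sigma^iu_j$, which lies in $S_{ij}$.

\emph{Claim:} The points $\sigma^iB_j$ are linearly independent over
$\End(E)$.

\emph{Proof of Claim:} Suppose that $B=\sigma^iB_j$ occurs in a relation with
coefficient $r\neq0$. Then $rB$ is rational over the compositum of the fields
belonging to the other points. So $k(\gamma,rB)/k(\gamma)$ is unramified at
the pole of $\sigma^iu_j$. Being contained in $k(B)$, it is also totally
ramified there. Hence $rB\in E(k(\gamma))=E(k)$. As $r$ is an isogeny, this
gives $B\in E(k)$, contradicting $h(B)=\sigma^iu_j$.

The annihilator of $\sigma-1$ in the group ring
$\End(E)[\langle\sigma\rangle]$ is generated by
$1+\sigma+\dots+\sigma^{\ell-1}$. By the Claim, the points
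$P_j=\sigma B_j-B_j\in A(K')$ are therefore linearly independent over
$\Lambda$.
\end{proof}

\begin{Thm}\label{closedsub}
Let $K$ be a field which contains an algebraically closed field and is not
separably closed. Then Hilbert's Tenth Problem is undecidable over every
function field $F$ over $K$.
\end{Thm}
\begin{proof}
As $K$ is not real closed, no finite extension of $K$ is separably closed, by
the Artin--Schreier Theorem. By Lemmas \ref{finite} and \ref{prepare}, we may
assume that $F=K(C)$ for a curve $C$ with a split function, and we are free to
make further finite extensions of the constants.

Take a non-trivial finite Galois extension $L$ of $K$, and replace $K$ by the
fixed field of a subgroup of prime order $\ell$. Choose $E$ avoiding $C$ as in
Lemma \ref{avoid}(1) or (2). Next replace $L/K$ by $LK'/K'$, with $K'$ as in
Lemma \ref{points}. This extension is still cyclic of degree $\ell$, so
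Proposition \ref{tsen} provides a zero test. By \eqref{const} we have
$A(F)=A(K)$, and Theorem \ref{criterion} applies.
\end{proof}

\subsection{Constant fields containing a large field}
Two cases are left: separably closed imperfect fields, and fields of
characteristic $0$ which contain a large field but not $\overline{\Q}$. Here
largeness takes the place of Tsen's Theorem. Throughout this section, $k$ is
a large subfield of $K$, $\ell$ is a prime and $c\in k$ is not an $\ell$th
power in $K$. We assume that one of the following holds:
\begin{enumerate}
\item[(a)] $\chr K=0$ and $\zeta_\ell\in k$,
\item[(b)] $\chr K=\ell$.
\end{enumerate}
Let $E$ be an elliptic curve over $k$ with $\End(E)=\Z$. Fix a uniformizer
$\tau\in k(E)$ at the origin, so that the completion of $K(E)$ there is
$K((\tau))$. Let $\mathcal{S}$ be the ring of functions in $k(E)$ which are
regular at all zeros of $\tau$.

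For a field $\Omega\supseteq k(E)$ and $g,\eps\in\Omega$, put
$u=\eps\tau g^3$. Provided that $\eps$, $\eps-\tau$, $1+u$ and $c+u$ are
non-zero, we define a cyclic algebra $\mathcal{A}$ and an \'etale algebra
$\Omega_\theta$ over $\Omega$ as follows:
$$\begin{array}{llll}
\text{in case (a),}&\mathcal{A}=(c,\,1-\eps/\tau),&
\theta=\dfrac{c+u}{1+u},&\Omega_\theta=\Omega[T]/(T^\ell-\theta);\\[3mm]
\text{in case (b),}&\mathcal{A}=[\eps/\tau,\,c),&
\theta=\dfrac{\eps}{\tau(1+u)},&\Omega_\theta=\Omega[T]/(\wp(T)-\theta).
\end{array}$$
Let $\Psi(g,\eps)$ say that the four elements are non-zero and that
$\mathcal{A}$ splits over every field factor of $\Omega_\theta$. The last
condition is a norm equation over $\Omega_\theta$, so $\Psi$ is an existential
formula with parameters in $k(E)$.

\begin{Lem}\label{integral}
\leavevmode
\begin{enumerate}
\item If $\eps\in K$, $g\in K((\tau))$ and $\Psi(g,\eps)$ holds in
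$K((\tau))$, then $g\in K[[\tau]]$.
\item If $g\in\mathcal{S}$, then $\Psi(g,\eps)$ holds in the function field
$k((\eps))(E)$, where $\eps$ is the variable of $k((\eps))$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $v$ be the $\tau$-adic valuation, and suppose $v(g)<0$. Then
$v(u)\leq-2$. In case (a) this gives $v(\theta-1)>0$, and in case (b) it gives
$v(\theta)>0$. By Hensel's Lemma, $K((\tau))$ is a factor of
$K((\tau))_\theta$, so $\mathcal{A}$ splits over $K((\tau))$.

In case (a), $1-\eps/\tau$ is then a norm from the unramified extension
$K(c^{1/\ell})((\tau))$ of degree $\ell$. This is impossible, as its value is
$-1$. In case (b), $c$ is a norm from the extension given by
$\wp(W)=\eps/\tau$, which is totally ramified of degree $\ell$. But the
residue of a unit which is a norm from such an extension is an $\ell$th power
in $K$, and $c$ is not.

(2) Put $\Omega=k((\eps))(E)$. The four elements are non-zero, since $\eps$ is
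transcendental over $k(E)$. Let $M$ be a field factor of $\Omega_\theta$. By
Theorem \ref{lgp}, it suffices to show that $\mathcal{A}$ splits over $M_w$ for
every discrete valuation $w$ on $M$.

\emph{Claim:} $M_w$ carries a henselian valuation $w'$ which is trivial on $k$
and satisfies $w'(\eps)>0$.

\emph{Proof of Claim:} The group $1+\eps k[[\eps]]$ is divisible by all primes
other than the characteristic, so $w$ vanishes on it. Hence $w(\eps f)\geq0$
for all $f\in k[[\eps]]$. Thus $w$ is bounded below on the group
$k[[\eps]]^\times$, and so vanishes on it. If $w(\eps)>0$, take $w'=w$.
Otherwise $w$ is trivial on $k((\eps))$, and its residue field is a finite
extension of $k((\eps))$. Then take for $w'$ the composition of $w$ with the
prolongation of the $\eps$-adic valuation.

Assume first that $w'(\tau)\leq0$. Then $w'(\eps/\tau)>0$. By Hensel's Lemma,
$1-\eps/\tau$ is an $\ell$th power in $M_w$ in case (a), and
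$\eps/\tau\in\wp(M_w)$ in case (b). So $\mathcal{A}$ splits over $M_w$.

Now assume that $w'(\tau)>0$. Then the restriction of $w'$ to $k(E)$ belongs
to a zero of $\tau$. Hence $w'(g)\geq0$ and $w'(u)>0$. In case (a), we get
$w'(\theta/c-1)>0$. As $\theta$ is an $\ell$th power in $M$, Hensel's Lemma
shows that $c$ is an $\ell$th power in $M_w$. In case (b), the element
$$\frac{\eps}{\tau}-\theta=\frac{\eps^2g^3}{1+u}$$
has positive value. As $\theta\in\wp(M)$, we get $\eps/\tau\in\wp(M_w)$. Again
$\mathcal{A}$ splits over $M_w$ in both cases.
\end{proof}

\begin{Prop}\label{largetest}
There is a zero test over $K$ with abelian variety $E$.
\end{Prop}
\begin{proof}
Take $Y=A=E$, $y_0=0$ and $P=\mathrm{id}$. Choose a second uniformizer
$\eta\in k(E)$ at the origin which is a unit at the other zeros of $\tau$.
Let $\Theta(Q,e)$ say:
\begin{quote}
$Q=0$, or $Q$ is an affine point, $\tau$ is regular at $e$, and there are
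$g_1,g_2$ with $\Psi(g_1,\tau(e))$, $\Psi(g_2,\tau(e))$ and
$1+\eta g_2=\tau\,x(Q)\,g_1$.
\end{quote}
Here $\tau(e)$ is the value of the function $\tau$ at the point $e$, while
$\tau$ and $\eta$ on their own are parameters from $k(E)$.

Let $e\in E(K)$, and suppose that $\Theta(Q,e)$ holds in $K((\tau))$ with
$Q\neq0$. By Lemma \ref{integral}(1), $g_1$ and $g_2$ are integral. So
$1+\eta g_2$ is a unit, and $x(Q)$ has negative value. This gives $Q(y_0)=0$,
and proves (Z2).

For (Z1), let $Q=rP$ with $r\in\Z\setminus\{0\}$. Then $x(Q)$ has a pole at
the origin, so $g=1/(\tau x(Q))$ is regular there. By weak approximation,
there is $g_2\in\mathcal{S}$ so close to $-1/\eta$ at the other zeros of
$\tau$ that $g_1=g\cdot(1+\eta g_2)$ lies in $\mathcal{S}$. Expansion at the
origin gives a point $e\in E(k((\eps)))$ with $\tau(e)=\eps$. By Lemma
\ref{integral}(2), $\Theta(Q,e)$ holds in $k((\eps))(E)$.

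By Theorem \ref{ec}, $k((\eps))$ embeds over $k$ into an ultrapower $k^*$ of
$k$. Then $k((\eps))(E)$ embeds over $k(E)$ into the corresponding ultrapower
of $k(E)$, and $e$ is sent to a point of $E(k^*)$. By {\L}o\'s's Theorem,
there is $e'\in E(k)$ such that $\Theta(Q,e')$ holds in $k(E)$, and hence in
$K(E)$.
\end{proof}

\subsection{Undecidability}
We now put the pieces together.

\begin{Thm}\label{main}
Let $K$ be a field which is neither algebraically nor real closed. Assume that
$K$ has positive characteristic or contains a large subfield. Then Hilbert's
Tenth Problem is undecidable over every function field $F$ over $K$.
\end{Thm}
\begin{proof}
By the Artin--Schreier Theorem, no finite extension of $K$ is algebraically or
real closed. So by Lemmas \ref{finite} and \ref{prepare} we may assume that
$F=K(C)$ for a curve $C$ with a split function.

Assume first that $\chr K=p>0$. If $F$ does not contain $\Fpbar$, the
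statement is the main result of \cite{ES17}. Otherwise $\Fpbar\subseteq K$. If
$K$ is not separably closed, Theorem \ref{closedsub} applies. If $K$ is
separably closed, then it is large and imperfect, so we are in case (b) of
section 3.3 with $k=K$. Choose $E$ avoiding $C$ as in Lemma \ref{avoid}(3).
Proposition \ref{largetest} gives a zero test with $\Lambda=\Z$, we have
$E(F)=E(K)$ by \eqref{const}, and Theorem \ref{rank} gives two independent
points in $E(K)$. Now apply Theorem \ref{criterion}.

Assume next that $\chr K=0$, and let $k$ be the relative algebraic closure in
$K$ of a large subfield. Then $k$ is large. If $k$ is algebraically closed,
Theorem \ref{closedsub} applies. Otherwise, some finite extension $k'$ of $k$
has a cyclic extension of prime degree $\ell$. We may adjoin $\zeta_\ell$ to
$k'$, as this has degree prime to $\ell$. So there is $c\in k'$ which is not
an $\ell$th power in $k'$. Since $K/k$ is regular, $k'$ is relatively
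algebraically closed in $Kk'$, and $c$ is not an $\ell$th power in $Kk'$
either. Replacing $k$, $K$ and $F$ by $k'$, $Kk'$ and $Fk'$, we are in case
(a) of section 3.3. We choose $E$ as in Lemma \ref{avoid}(1) and conclude as
before.
\end{proof}

\begin{Cor}
Let $F$ be a function field in one variable of positive characteristic. If
Hilbert's Tenth Problem over $F$ is decidable for every finitely generated
ring of coefficients, then the constant field of $F$ is algebraically closed.
\end{Cor}

\begin{Cor}
Let $K$ be neither algebraically nor real closed. Assume that $K$ contains
$\overline{\Q}$, or is PAC, or admits a non-trivial henselian valuation. Then
Hilbert's Tenth Problem is undecidable over every function field over $K$.
\end{Cor}
\begin{proof}
In each case $K$ contains a large subfield.
\end{proof}

\begin{Ex}
Hilbert's Tenth Problem is undecidable over $K(t)$ for each of the following
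fields $K$:
\begin{enumerate}
\item every algebraic extension of $\C(s)$ or of $\Fpbar(s)$ other than the
algebraic closure, for instance the maximal abelian extension, the maximal
prosolvable extension, or the separable closure of $\Fpbar(s)$;
\item the field $\C((\Gamma))$ for every non-divisible ordered abelian group
$\Gamma$, even if $\Gamma$ is $2$-divisible;
\item the fixed field of a $3$-Sylow subgroup of the absolute Galois group of
$\Q$, which is large (see \cite{Pop14}) and has no extension of even degree.
\end{enumerate}
\end{Ex}

\begin{Rem}
A finitely generated extension of transcendence degree $n\geq2$ of a field $k$
is a function field over $k(s_1,\dots,s_{n-1})$. So for algebraically closed
$k$, Theorem \ref{closedsub} contains the undecidability results of
\cite{KR92}, \cite{Eis04} and \cite{Eis12}. It cannot be pushed to the field
$k(t)$ by a limit argument of the obvious kind, because the parameters of our
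formulae depend on the extension $L/K$, which disappears in the algebraic
closure.
\end{Rem}

\end{document}
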